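\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,mathptmx}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\si}{si}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eu}{\mathrm{e}}

\title{Macaulay inequalities for $g$-vectors of broken circuit complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05B35, 05E45, 13F55}
\keywords{Broken circuit complex, $g$-vector, $h$-vector, matroid, $O$-sequence}

\begin{document}

\begin{abstract}
A question of Swartz from 2003 asks whether the differences $g_i=h_i-h_{i-1}$ of the $h$-vector $(h_0,\ldots,h_s)$ of the broken circuit complex of a matroid satisfy Macaulay's inequalities
$$g_{i+1}\le g_i^{\langle i\rangle}\quad\text{for }\ 1\le i<s/2.$$
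We prove that they do, for every matroid. In fact, the inequalities continue to hold beyond the middle of the $h$-vector, for as long as $g_i\ge0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a loopless matroid on a linearly ordered set $E$. Removing the smallest element from a circuit produces a \emph{broken circuit}, and the subsets of $E$ that contain no broken circuit form the \emph{broken circuit complex} $BC(M)$. This construction originates in the work of Whitney \cite{Wh32}, Rota \cite{Ro64} and Brylawski \cite{Bry77}. The face numbers of $BC(M)$ are, up to sign, the coefficients of the characteristic polynomial of $M$. We write $(h_0,\ldots,h_s)$, with $h_s\neq0$, for the $h$-vector of $BC(M)$, and we set $g_0=1$ and $g_i=h_i-h_{i-1}$.

Juhnke-Kubitzke and Le \cite{JKL} proved that if these $h$-vectors are unimodal throughout a minor-closed class of matroids, then they are also \emph{strongly flawless}, that is, $h_i\le h_j$ whenever $i\le j\le s-i$. By a theorem of Huh \cite{Hu15}, this applied to matroids representable in characteristic zero. Ardila, Denham and Huh \cite{ADH} later established log-concavity without any assumption of representability; another proof appears in \cite{BEST}. Together, these results give the following.

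\begin{theorem}[{\cite[Theorem 1.4]{ADH}, \cite[Theorem 1.2]{JKL}}]\label{known}
The $h$-vector of the broken circuit complex of a loopless matroid is positive, log-concave and strongly flawless.
\end{theorem}

In particular, the \emph{$g$-vector} $(g_0,\ldots,g_{\lfloor s/2\rfloor})$ is nonnegative. More is known for independence complexes of matroids, whose $h$-vectors are among those of broken circuit complexes \cite{Bry77}. For them, strong flawlessness is due to Chari \cite{Ch97}, and Swartz \cite{Sw03} showed that the $g$-vector is an \emph{$O$-sequence}, i.e., the Hilbert function of a standard graded algebra. Hausel and Sturmfels \cite{HS02} obtained the latter result for matroids representable over $\mathbb Q$. Further inequalities for independence complexes can be found in \cite{BST,LS}. The following question was raised in \cite[Section 5]{Sw03} and again in \cite[Section 4]{JKL}.

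\begin{question}\label{que}
Is the $g$-vector of every broken circuit complex an $O$-sequence?
\end{question}

To our knowledge this question has remained open. It does not follow from Theorem \ref{known} (see Section \ref{sec4}). Nor does Swartz's method apply to it. That method uses a \emph{$g$-element} in an Artinian reduction $A$ of the Stanley--Reisner ring, namely a linear form $\ell$ such that $\ell^{s-2i}\colon A_i\to A_{s-i}$ is injective for all $i\le s/2$. For the broken circuit complex of the graph $K_{2,5}$ no such form exists \cite[Section 5]{Sw03}.

The aim of this paper is to answer Question \ref{que} affirmatively for all matroids. Our result covers the entire increasing part of the $h$-vector, which can be much longer than its first half. Macaulay's operator $a\mapsto a^{\langle i\rangle}$ is recalled in Section \ref{sec2}.

\begin{theorem}\label{main}
For every loopless matroid $M$,
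$$g_{i+1}\le g_i^{\langle i\rangle}\quad\text{for all }\ i\ge1\ \text{ with }\ g_i\ge0.$$
Thus, if $p$ is the largest index with $g_p>0$, then $(g_0,\ldots,g_p)$ is an $O$-sequence. In particular, the $g$-vector of $BC(M)$ is an $O$-sequence.
\end{theorem}

Even for independence complexes, this goes beyond the range $i<s/2$ treated in \cite{Sw03}; see Corollary \ref{cor:in}. It also implies that the $h$-vector of $BC(M)$ is the Hilbert function of an algebra with the strong Lefschetz property (Corollary \ref{cor:slp}).

The proof examines a smallest counterexample $M$, in which $g_d$ is too large compared with $g_{d-1}$. As in \cite{JKL}, we use deletion and contraction. The Hodge--Riemann relations of \cite{ADH} show that $g_{d-1}(M/e)\le g_{d-1}(M)$ for every $e\in E$ (Lemma \ref{compare}). This completes the induction unless the $h$-vectors of \emph{all} contractions $M/e$ are already decreasing in degree $d-2$. In that case, a second application of the Hodge--Riemann relations gives an upper bound for $\sum_e h_{d-1}(M/e)$ (Lemma \ref{upper}), while an entropy estimate gives a lower bound (Lemma \ref{entropy}). The two bounds turn out to be incompatible.

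Section \ref{sec2} collects the background material. Theorem \ref{main} and its corollaries are proved in Section \ref{sec3}, and Section \ref{sec4} contains some remarks and a question.

\section{Preliminaries}\label{sec2}

\subsection{Matroids and broken circuit complexes}

Our reference for matroids is \cite{Ox11}. We write $M-X$, $M/X$ and $M|X$ for deletion, contraction and restriction. The \emph{simplification} $\si(M)$ of an ordered loopless matroid is obtained by keeping the smallest element of each parallel class.

Let $M$ be loopless of rank $r$, with Tutte polynomial $T(M;x,y)$. Then $T(M;x,0)=\sum_i h_i(M)x^{r-i}$; see \cite{Bj92}. We put $h_i(M)=0$ outside the range of the $h$-vector, and also when $M$ has a loop. We will use the following standard facts; see \cite[Section 2]{JKL}. If $e$ is not a coloop, then
\begin{equation}\label{dc}
h_i(M)=h_i(M-e)+h_{i-1}(M/e),
\end{equation}
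and the same recursion holds for $g_i$. The $h$-vector does not change under simplification, under deletion of a coloop, or when a direct sum is replaced by a parallel connection. The number $\beta(M)=h_{r-1}(M)$ is Crapo's \emph{beta invariant}, and it is nonzero exactly when $M$ is connected.

\subsection{$O$-sequences}

For positive integers $a$ and $d$ there is a unique expansion
\begin{equation}\label{expansion}
a=\sum_{k=k_0}^d\binom{y_k+k}{k},\qquad y_d\ge\cdots\ge y_{k_0}\ge0,\quad k_0\ge1.
\end{equation}
One sets
$$a^{\langle d\rangle}=\sum_k\binom{y_k+k+1}{k+1},\qquad \partial_d(a)=\sum_k\binom{y_k+k-1}{k-1},$$
and $0^{\langle d\rangle}=\partial_d(0)=0$. The function $\partial_d$ is nondecreasing and satisfies $\partial_d(a)\le a$. For $d\ge2$, the conditions $\partial_d(a)\le b$ and $a\le b^{\langle d-1\rangle}$ are equivalent.

Order the monomials of degree $d$ in $x_0,x_1,\ldots$ so that $u$ precedes $u'$ if $u$ has the smaller exponent in the last variable where they differ. For a set $U$ of such monomials, let $\partial U$ be the set of their divisors of degree $d-1$. Macaulay's theorem says that $|\partial U|\ge\partial_d(|U|)$. If $U$ is an initial segment, then equality holds and $\partial U$ is again an initial segment. Consequently, a sequence $(1,a_1,\ldots,a_p)$ of nonnegative integers is an $O$-sequence, or equivalently counts an order ideal of monomials by degree, if and only if $\partial_d(a_d)\le a_{d-1}$ for $2\le d\le p$. See \cite[Chapter II]{Sta96}.

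The next lemma is a form of a known inequality; compare \cite{BFS,AFL}.

\begin{lemma}\label{glue}
For $d\ge2$ and $a,b\ge0$ one has $\partial_d(a+b)\le\max\{\partial_d(a)+\partial_{d-1}(b),\,b\}$.
\end{lemma}

\begin{proof}
Let $U$ consist of the first $a$ monomials of degree $d$ in $x_1,x_2,\ldots$, and let $V$ consist of the first $b$ monomials of degree $d-1$ in $x_0,x_1,\ldots$. Then $V=V_0\sqcup x_0\partial V$, where $V_0$ is an initial segment in $x_1,x_2,\ldots$. Hence
$$\partial(U\cup x_0V)=(\partial U\cup V_0)\sqcup x_0\partial V.$$
One of the initial segments $\partial U$ and $V_0$ contains the other, so the size of this set is the stated maximum. Now apply Macaulay's theorem.
\end{proof}

\subsection{Intersection numbers}\label{sec:hodge}

Let $M$ be loopless of rank $r\ge1$. Its Chow ring $A(M)$, taken over $\mathbb R$, is generated by classes $x_F$ indexed by the nonempty proper flats \cite{AHK}. The classes
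$$\alpha=\sum_{F\ni e}x_F\qquad\text{and}\qquad\omega=\sum_{F\not\ni e}x_F$$
do not depend on $e\in E$. (The class $\omega$ is usually called $\beta$.) By \cite[Theorem 1.1]{LRS}, the unsigned Chern--Schwartz--MacPherson cycles of $M$ define a linear map $I_M\colon A(M)\to\mathbb R$ with
$$I_M(x_{F_1}\cdots x_{F_k})=\prod_{i=0}^k\beta\big((M|F_{i+1})/F_i\big)$$
for each flag of flats $\emptyset=F_0\subsetneq F_1\subsetneq\cdots\subsetneq F_{k+1}=E$. We need three properties of this map.

First, Theorems A and C of \cite{BEST} give, on taking the coefficient of $w^{|E|-r}$ in Theorem A,
\begin{equation}\label{best}
\sum_{i,j}I_M(\alpha^i\omega^j)\,x^iy^jz^{r-1-i-j}=\sum_kh_k(M)(x+y)^{r-1-k}(y+z)^k.
\end{equation}
In particular, $I_M(\alpha^i)=h_{r-1-i}(M)$.

Second, for each nonempty proper flat $F$ there is a ring homomorphism $\varphi_F\colon A(M)\to A(M|F)\otimes A(M/F)$; see \cite[Section 2]{BHMPW}. It sends $x_G$ to $x_G\otimes1$ if $G\subsetneq F$, to $1\otimes x_{G-F}$ if $G\supsetneq F$, and to $0$ if $F$ and $G$ are incomparable. Moreover,
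$$\varphi_F(\alpha)=1\otimes\alpha,\qquad\varphi_F(\omega)=\omega\otimes1,\qquad\varphi_F(x_F)=-\alpha\otimes1-1\otimes\omega.$$
Since $I_M$ is given by a product over the steps of a flag, we have
\begin{equation}\label{restrict}
I_M(x_F\,\eta)=(I_{M|F}\otimes I_{M/F})(\varphi_F(\eta))\quad\text{for }\ \eta\in A(M).
\end{equation}

Third, suppose that $M$ is connected, so that $s=r-1$, and fix $2\le d\le s$. Define a symmetric bilinear form on $A^1(M)\oplus\mathbb R\delta$ by
$$\langle\eta,\eta'\rangle=I_M(\eta\eta'\alpha^{s-d}),\qquad\langle\eta,\delta\rangle=I_M(\eta\alpha^{s-d}),\qquad\langle\delta,\delta\rangle=I_M(\alpha^{s-d})$$
for $\eta,\eta'\in A^1(M)$. Then \emph{this form has at most one positive eigenvalue}. Indeed, pull $A(M)$ back to the conormal fan of $M$, and interpret $\delta$ as the class of that name in \cite{ADH}. By \cite[Theorem 1.1]{ADH} and the projection formula, $I_M(\eta)=\deg(\eta\,\delta^{|E|-2-k})$ for $\eta\in A^k(M)$. So our form is $(\eta,\eta')\mapsto\deg(\eta\eta'\alpha^{s-d}\delta^{|E|-4-s+d})$. As $\alpha$ and $\delta$ are limits of strictly convex classes, the claim follows from the mixed Hodge--Riemann relations in degree one for the conormal fan \cite[Section 5]{ADH}.

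Call a class $\eta$ \emph{positive} if $\langle\eta,\eta\rangle>0$ and $\langle\eta,\alpha\rangle>0$. Since $\langle\alpha,\alpha\rangle=h_{d-2}>0$, positive classes satisfy the reverse Cauchy--Schwarz inequality
\begin{equation}\label{rcs}
\langle\eta,\eta'\rangle\ge\sqrt{\langle\eta,\eta\rangle\langle\eta',\eta'\rangle}>0.
\end{equation}
The class $\xi=\delta-\alpha$ satisfies
$$\langle\xi,\alpha\rangle=g_{d-1}\qquad\text{and}\qquad\langle\xi,\xi\rangle=g_d-g_{d-1}.$$
Thus $\xi$ is positive precisely when $g_d>g_{d-1}>0$.

\section{Macaulay inequalities for $g$-vectors of broken circuit complexes}\label{sec3}

In this section we prove Theorem \ref{main} and derive its consequences. We start with two applications of \eqref{rcs}. The idea of testing the Hodge--Riemann relations on additional classes, in order to get more than log-concavity, was used earlier in \cite{HSW,BST}.

\begin{lemma}\label{compare}
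Let $M$ be simple and connected, and let $d\ge2$. If $g_d(M)>g_{d-1}(M)>0$, then $g_{d-1}(M/e)\le g_{d-1}(M)$ for every $e\in E$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of proper flats $F\ni e$ such that $e$ is not a coloop of $M|F$. Put $Y=\sum_{F\in\mathcal F}x_F$ and $Z_M=\alpha-Y$. Among the flats $F$ occurring in $Z_M$, only $F=\{e\}$ has $\beta(M|F)\ne0$. So \eqref{restrict} gives
\begin{equation}\label{Z}
I_M(Z_M\alpha^i)=h_{r-2-i}(M/e).
\end{equation}
This identity holds for every simple matroid of rank $r\ge2$. It implies that
$$\langle Y,\xi\rangle=g_{d-1}(M)-g_{d-1}(M/e).$$

Let $F\in\mathcal F$. No flat occurring in $Z_M$ contains $F$, so $\varphi_F(Z_M)=Z_{M|F}\otimes1$. By \eqref{Z} and \eqref{dc},
$$I_{M|F}(Z_{M|F})=\beta((M|F)/e)\le\beta(M|F).$$
Since $I_{M/F}(\alpha^{s-d})\ge0$, we deduce from \eqref{restrict} that
$$\langle Y,Z_M\rangle\le\sum_{F\in\mathcal F}\beta(M|F)\,I_{M/F}(\alpha^{s-d})=\langle Y,\delta\rangle.$$
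Hence $\langle Y,Y\rangle=\langle Y,\alpha\rangle-\langle Y,Z_M\rangle\ge-\langle Y,\xi\rangle$.

Suppose that $\langle Y,\xi\rangle<0$. Then $\langle Y,Y\rangle>0$ and $\langle Y,\alpha\rangle>\langle Y,\delta\rangle\ge0$. So both $Y$ and $\xi$ are positive, which contradicts \eqref{rcs}.
\end{proof}

The second application bounds $\sum_eh_{d-1}(M/e)$ from above when no contraction has an increasing $h$-vector in degree $d-1$.

\begin{lemma}\label{upper}
Let $M$ be simple and connected of rank $r=s+1$, let $d\ge2$, and put $\Delta=g_d-g_{d-1}$. Assume that $0<g_{d-1}\le d\Delta$ and that $g_{d-1}(M/e)\le0$ for all $e\in E$. Set $\tau=g_d/h_d$ and $t=\Delta/g_d$, and let $\psi$ be a real number with $\psi h_d\le\sum_eh_{d-1}(M/e)$. Then for every real $m\ge0$,
\begin{equation}\label{hodge}
\tau-t\ \ge\ \frac{2m\tau(1-t)}{r}+\frac ts\Big((1+m)^2\psi-\frac{m^2r}{2}\Big).
\end{equation}
\end{lemma}

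\begin{proof}
Write $g=g_{d-1}$ and $j=r-d$, so that $1\le j\le s$. From \eqref{best} we read off
\begin{gather*}
\langle\omega,\delta\rangle=jh_{d-1}+dh_d,\qquad\langle\omega,\alpha\rangle=(j+1)h_{d-2}+(d-1)h_{d-1},\\
\langle\omega,\omega\rangle=\tbinom{j+1}2h_{d-2}+j(d-1)h_{d-1}+\tbinom d2h_d.
\end{gather*}
Thus the class $\omega'=\omega-j\alpha-d\delta$ satisfies $\langle\omega',\alpha\rangle=-g$ and $\langle\omega',\xi\rangle=g$, and
$$W:=-\langle\omega',\omega'\rangle=\tbinom{j+1}2h_{d-2}+djh_{d-1}+\tbinom{d+1}2h_d-jg\le\tbinom{r+1}2h_d-dg.$$
For the last step we used $h_{d-2}\le h_d$ and $h_{d-1}\le h_d-g$. As $g\le d\Delta$, it follows that
\begin{equation}\label{W}
g^2+\Delta W\le\tbinom{r+1}2\Delta h_d.
\end{equation}

Next let $X=\sum_ex_{\{e\}}$, $P=\sum_eh_{d-1}(M/e)$ and $P'=\sum_eh_{d-2}(M/e)$. By assumption $P'\ge P$. Using \eqref{restrict}, and \eqref{best} for the matroids $M/e$, we get
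$$\langle X,\delta\rangle=P,\quad\langle X,\alpha\rangle=P',\quad\langle X,\omega\rangle=0,\quad\langle X,X\rangle=-jP'-(d-1)P.$$
Put $\mu=m/r$, $\lambda=(1+m)/s$ and $\eta=\alpha+\lambda X-\mu\omega'$. Then $\langle\eta,\alpha\rangle>0$ and $\langle\eta,\xi\rangle\le(1-\mu)g$. Moreover,
\begin{align*}
\langle\eta,\eta\rangle={}&h_{d-2}+2\mu g-\mu^2W\\
&+2\lambda P'+2\lambda\mu(jP'+dP)-\lambda^2\big(jP'+(d-1)P\big).
\end{align*}
The coefficient of $P'$ here is $\lambda(2+2\mu j-\lambda j)$, which is nonnegative because $j\le s$ and $r\le2s$. Replacing $P'$ by $P$ therefore gives
$$\langle\eta,\eta\rangle\ge h_{d-2}+2\mu g-\mu^2W+(1+m)^2P/s.$$

We have $\Delta\langle\eta,\eta\rangle\le(1-\mu)^2g^2$. This is trivial if $\langle\eta,\eta\rangle\le0$, and otherwise it follows from \eqref{rcs} for $\eta$ and $\xi$. Since $g^2-\Delta h_{d-2}=g_d^2-\Delta h_d$, we obtain
$$g_d^2-\Delta h_d-2\mu gg_d+\mu^2(g^2+\Delta W)\ge(1+m)^2\Delta\psi h_d/s.$$
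Now insert \eqref{W}, divide by $g_dh_d$, and use $(r+1)/r\le r/s$.
\end{proof}

For the lower bound we use a combinatorial model of the $h$-vector. To an ordered matroid $M$ we assign a family $\cR(M)$ of subsets of $E$. Set $\cR(M)=\emptyset$ if $M$ has a loop, and $\cR(M)=\{\emptyset\}$ if $E=\emptyset$. Otherwise let $f=\max E$ and set
$$\cR(M)=\begin{cases}\cR(M-f)&\text{if $f$ is a coloop},\\ \cR(M-f)\sqcup\{R\cup f: R\in\cR(M/f)\}&\text{otherwise}.\end{cases}$$
This is the usual recursion for internally passive sets; compare \cite{Bj92}. By \eqref{dc}, the family $\cR_k(M)$ of $k$-element members has size $h_k(M)$. An immediate induction shows that deleting an element parallel to a smaller one does not change $\cR(M)$. Hence $\cR(M)=\cR(\si(M))$ for loopless $M$.

\begin{lemma}\label{weights}
Let $M$ be simple, let $f\in E$, and give $N=\si(M/f)$ any linear order. For an element $p$ of $N$, let $w(p)$ be the size of its parallel class in $M/f$. Then for all $k$,
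$$h_k(M)\ge\sum_{R\in\cR_k(N)}\ \prod_{p\in R}w(p).$$
\end{lemma}

\begin{proof}
We use induction on the size of $N$, the case of empty $N$ being clear. Let $p$ be the largest element of $N$, with parallel class $\{e_1,\ldots,e_w\}$ in $M/f$. Put $M_l=M-\{e_{l+1},\ldots,e_w\}$ for $0\le l\le w$. Then $\si(M_0/f)=N-p$. By induction, the sets $R$ not containing $p$ contribute at most $h_k(M_0)\le h_k(M)$. This settles the case where $p$ is a coloop of $N$.

In the other case, $e_l$ is not a coloop of $M_l$ for any $l\ge1$, so
$$h_k(M)=h_k(M_0)+\sum_{l=1}^wh_{k-1}(\si(M_l/e_l)).$$
Contracting the point $f$ of $\si(M_l/e_l)$ and simplifying yields $\si(N/p)$. Each element $q$ of $\si(N/p)$ arises in this way from a parallel class of size at least $w(q)$. Indeed, $e_l$ is not on the line spanned by $f$ and $q$, so the points of that line stay distinct in $M_l/e_l$. By induction, each of the $w=w(p)$ summands above is at least $\sum_{R\in\cR_{k-1}(N/p)}\prod_{q\in R}w(q)$. This accounts for the sets containing $p$.
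\end{proof}

Let $M$ be simple and $e\in R\in\cR(M)$. Call the pair $(R,e)$ \emph{good} if $R-e\in\cR(M/e)$, and \emph{bad} otherwise. Let $B_k(M)$ be the number of bad pairs with $|R|=k$. Counting good pairs gives
\begin{equation}\label{good}
\sum_{e\in E}h_{k-1}(M/e)\ge kh_k(M)-B_k(M).
\end{equation}
The next lemma shows that a typical set $R$ can have many bad elements only if $h_k(M)$ is exponentially large. Put
$$c_k=\sum_{i=2}^k\Big(1-\frac1{2i-2}\Big).$$

\begin{lemma}\label{entropy}
Let $M$ be simple, let $k\ge1$, and assume that $h_k>0$. Put $b=B_k(M)/h_k$ and $u=h_{k-1}/h_k$. Then $b\le k-1$, and
\begin{equation}\label{ent}
b\ln2\le\ln h_k+k\ln u+c_k(u-1).
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on $|E|$. Let $f=\max E$. If $f$ is a coloop, then deleting it changes none of the quantities involved. So assume that it is not. Let $N=\si(M/f)$, and let $L$ be the set of elements $p$ of $N$ with $w(p)\ge2$. For $e\neq f$ we have
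$$\cR(M/e)=\cR((M-f)/e)\sqcup\{R\cup f:R\in\cR(M/f/e)\}.$$
Thus a pair $(R,e)$ with $f\notin R$ is good in $M$ exactly when it is good in $M-f$. For $R\in\cR(N)$ the pair $(R\cup f,f)$ is good. The pair $(R\cup f,e)$ is good if $(R,e)$ is good in $N$ and $e\notin L$, since then $\cR(M/f/e)=\cR(N/e)$. It follows inductively that every nonempty member of $\cR(M)$ belongs to a good pair, whence $b\le k-1$. It also follows that
\begin{equation}\label{badrec}
B_k(M)\le B_k(M-f)+B_{k-1}(N)+\sum_{R\in\cR_{k-1}(N)}|R\cap L|.
\end{equation}

For $k=1$ both sides of \eqref{ent} vanish, so let $k\ge2$. Put $q=h_{k-1}(N)/h_k$ and $q'=h_{k-2}(N)/h_{k-1}$. If $q=0$, then \eqref{ent} follows from the statement for $M-f$, because its right side increases with $u$. So let $q>0$, and let $\bar l$ be the average of $|R\cap L|$ over $\cR_{k-1}(N)$. Lemma \ref{weights} and Jensen's inequality give $h_{k-1}\ge2^{\bar l}h_{k-1}(N)$, that is,
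\begin{equation}\label{jensen}
0\le\bar l\ln2\le\ln(u/q).
\end{equation}
The ratio corresponding to $u$ for $N$ in degree $k-1$ is $u_2=uq'/q$. If $q=1$, then \eqref{badrec}, \eqref{jensen} and induction yield
$$b\ln2\le\ln h_k+(k-1)\ln u_2+c_{k-1}(u_2-1)+\ln u.$$
This implies \eqref{ent}, since in this case $u_2\le u$ and $u\ge1$.

Now let $0<q<1$, so that also $0<q'<1$. The ratio for $M-f$ in degree $k$ is $u_1=u(1-q')/(1-q)$. By \eqref{badrec}, \eqref{jensen} and induction,
\begin{align*}
b\ln2\le{}&(1-q)\big[\ln((1-q)h_k)+k\ln u_1+c_k(u_1-1)\big]\\
&+q\big[\ln(qh_k)+(k-1)\ln u_2+c_{k-1}(u_2-1)+\ln(u/q)\big].
\end{align*}
Subtracting the right side of \eqref{ent} from this bound leaves
\begin{equation}\label{error}
\Big(1-\frac1{2k-2}\Big)q(1-u_2)+(1-q)\ln(1-q')-(k-1)D,
\end{equation}
where
$$D=q\ln\frac q{q'}+(1-q)\ln\frac{1-q}{1-q'}=\int_{q'}^q\frac{q-x}{x(1-x)}\,dx\ge0.$$
Put $a=q(1-q')$. We have $u_2\ge q'$ by \eqref{jensen}, and $\ln(1-q')\le-q'$. So \eqref{error} is at most
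$$(q-q')-\frac a{2k-2}-(k-1)D.$$
This is negative if $q\le q'$. If $q>q'$, then the integral shows that $D\ge(q-q')^2/(2a)$, and the expression is nonpositive by the AM--GM inequality.
\end{proof}

Two numerical lemmas remain. For an integer $z\ge2$, put $v_z=1$ if $z=2$, and $v_z=z-\frac32$ otherwise. The first lemma quantifies the failure of a Macaulay inequality.

\begin{lemma}\label{failure}
Let $d\ge2$, and let $a,g$ be positive integers with $g<\partial_d(a)$. Then there is an integer $z\ge2$ such that $a<\binom{z+d}d$ and $d(a-g)\ge v_zg$.
\end{lemma}

\begin{proof}
Expand $a$ as in \eqref{expansion}, and put $z=\max\{2,y_d+1\}$ and $v=v_z$. Then $a<\binom{z+d}d$. Write $w_k(y)=\binom{y+k-1}{k-1}$, so that $\binom{y+k}k=(1+\frac yk)w_k(y)$. As $g\le\partial_d(a)-1$,
$$d(a-g)-vg\ge d+v+\sum_{k=k_0}^dT_k,\quad\text{where}\quad T_k=\Big(\frac{dy_k}k-v\Big)w_k(y_k).$$
If $z=2$, then $T_k\ge-1$ for all $k$ and we are done.

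Let $z\ge3$. Then $T_d=\frac12w_d(z-1)=\frac12\sum_{k=1}^dw_k(z-2)$, and $T_1\ge-v$ if this term occurs. So it suffices to prove that
\begin{equation}\label{term}
-T_k\le\tfrac12w_{k+1}(z-2)\quad\text{for }\ 2\le k\le d-1.
\end{equation}
Let $y=y_k$. If $y=z-1$, then $T_k\ge0$. Otherwise put $n=z-2-y\ge0$. Since $d\ge k+1$, we have $-T_k\le(n+\frac12-\frac yk)w_k(y)$. On the other hand, the convexity of $w_k$ gives $w_k(y+l)\ge\big(1+\frac{l(k-1)}{y+1}\big)w_k(y)$, so
\begin{align*}
w_{k+1}(z-2)&=\frac ykw_k(y)+\sum_{l=0}^nw_k(y+l)\\
&\ge\Big(\frac yk+n+1+\frac{n(n+1)(k-1)}{2(y+1)}\Big)w_k(y).
\end{align*}
Thus \eqref{term} reduces to
$$\frac n2\le\frac{3y}{2k}+\frac{n(n+1)(k-1)}{4(y+1)}.$$
This is clear for $y=0$. For $y\ge1$ the product of the two summands is at least $3n^2/32\ge(n/4)^2$, and the AM--GM inequality finishes the proof.
\end{proof}

The second lemma will show that the bounds of Lemmas \ref{upper} and \ref{entropy} cannot both hold. Here $\eu$ denotes Euler's number.

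\begin{lemma}\label{numeric}
Let $d\ge5$ and $z\ge2$ be integers, and let $v=v_z$. Suppose that $2<b\le d-1$ and $0<\tau<1$ satisfy
\begin{equation}\label{mean}
\frac v\tau\le\frac{(2b-4)(v+b)+(d-b)(2b-6)}{(2b-4)+(d-b)}.
\end{equation}
Then $\binom{z+d}d\,\tau^{-1}(1-\tau)^d\,\eu^{-c_d\tau}<2^b$.
\end{lemma}

\begin{proof}
We must show that $KJ<1$, where
$$K=\tbinom{z+d}d\tau^z(1-\tau)^d\eu^{-c_d\tau}\qquad\text{and}\qquad J=\tau^{-z-1}2^{-b}.$$
We repeatedly use the bound $x^n\eu^{-cx}\le(n/(c\eu))^n$ for $x,n,c>0$. The right side of \eqref{mean} is a weighted mean of $v+b$ and $2b-6$. If $b\ge v+6$, then it is at most $2b-6$. Since $2/(\eu\ln2)<1.062$, we get
\begin{equation}\label{large}
J\le\frac18\Big(\frac{1.062\,(z+1)}v\Big)^{z+1}\quad\text{if }\ b\ge v+6.
\end{equation}

\noindent{\sf Case 1:} $z\ge4$.\\
Here $v\ge\frac52$ and $z+1=v+\frac52$. By Stirling's formula,
$$\tbinom{z+d}d\tau^z(1-\tau)^d\le\sqrt{\frac{z+d}{2\pi zd}}<\frac13.$$
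Also $c_d\ge0.73(d-1)$, because $c_5=71/24$ and $c_d/(d-1)$ increases with $d$.

Suppose that $b\ge v+6$. The right side of \eqref{mean} is at most $v+d$, so $c_d\tau\ge0.73(d-1)v/(v+d)\ge0.365v$. Moreover, $(1+\frac5{2v})^{v+5/2}$ decreases with $v$ and is thus at most $32$. By \eqref{large},
$$KJ\le\tfrac43\cdot1.062^{\,v+5/2}\,\eu^{-0.365v}<0.73.$$

Suppose that $b<v+6$, and put $y=b/v$. Then $1/\tau\le1+y$ and $c_d\ge0.73vy$. Hence
$$KJ\le\tfrac13(1+y)^{5/2}\exp\Big(vy\Big[\frac{\ln(1+y)}y-\frac{0.73}{1+y}-\ln2\Big]\Big).$$
As $\ln(1+y)\le y/\sqrt{1+y}$ and $x-0.73x^2\le1/2.92$ for all $x$, the square bracket is less than $-0.35$. So $KJ\le\frac13(1+y)^{5/2}\eu^{-0.875y}<0.91$.

\medskip
\noindent{\sf Case 2:} $z\in\{2,3\}$.\\
It is enough to prove the bounds
\begin{equation}\label{constants}
\begin{aligned}
J&<6.1,&K&<0.16&&\text{for }z=2,\\
J&<9.2,&K&<0.105&&\text{for }z=3.
\end{aligned}
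\end{equation}
If $b\ge v+6$, then \eqref{large} gives $J<4.1$ and $J<8.1$, respectively. If $b<v+6$, then the mean in \eqref{mean} can only increase when the weight $d-b$ is replaced by $1$. Using $1/x\ge(16-x)/64$ for $x>0$, we obtain
$$\frac v\tau\le b+v+\frac12-\frac{v+9/2}{2b-3}\le b+v+\frac12-\frac{(v+9/2)(19-2b)}{64}.$$
Thus $1/\tau\le\frac{75}{64}(b-\frac19)$ for $z=2$, and $1/\tau\le\frac{19}{24}(b+\frac15)$ for $z=3$. Accordingly, $J$ is at most
$$\Big(\frac{75}{64}\cdot\frac3{\eu\ln2}\Big)^32^{-1/9}<6.1\qquad\text{or}\qquad\Big(\frac{19}{24}\cdot\frac4{\eu\ln2}\Big)^42^{1/5}<9.2.$$

To bound $K$, note that $1-\tau\le\eu^{-\tau}$ gives
$$K\le\binom{z+d}z\Big(\frac z{\eu(d+c_d)}\Big)^z.$$
This bound decreases with $d$, as each ratio $(d+i)/(d+c_d)$ with $i\ge1$ does. It is less than $0.157$ for $(z,d)=(2,6)$, and less than $0.099$ for $(z,d)=(3,7)$. Three pairs $(z,d)$ are left. For these we use that $\ln K$ is concave in $\tau$, with its maximum at the smaller root of $c_d\tau^2-(z+d+c_d)\tau+z$. The rounded values are:
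$$\begin{array}{c|ccc}
(z,d)&(2,5)&(3,5)&(3,6)\\\hline
c_d&71/24&71/24&463/120\\
\text{root}&0.2145&0.2977&0.2524\\
\max K&0.1532&0.1046&0.089
\end{array}$$
This proves \eqref{constants}.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By log-concavity, $g_d>0$ implies $g_{d-1}>0$. By strong flawlessness, the $g$-vector is nonnegative. All assertions therefore follow once we show that
$$\partial_d(g_d)\le g_{d-1}\quad\text{whenever }\ d\ge1\ \text{ and }\ g_d>0.$$
This is trivial for $d=1$. Suppose that it fails for some loopless matroid $M$ and some $d\ge2$, and choose $M$ with $|E|$ minimal. Simplifying, deleting a coloop, and replacing a direct sum by a parallel connection all preserve the $h$-vector. So $M$ is simple and connected, of rank $r=s+1>d$. Furthermore,
$$g_d\ge\partial_d(g_d)>g_{d-1}>0.$$

We first claim that
\begin{equation}\label{allfail}
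g_{d-2}(M/e)<0\quad\text{for every }\ e\in E.
\end{equation}
Assume that $g_{d-2}(M/e)\ge0$ for some $e$. Put $a_1=g_d(M-e)$ and $a_2=\max\{g_{d-1}(M/e),0\}$. Then $g_d\le a_1+a_2$ by \eqref{dc}, and $a_2\le g_{d-1}$ by Lemma \ref{compare}. In particular, $a_1>0$. The minimality of $M$ gives
$$\partial_d(a_1)+\partial_{d-1}(a_2)\le g_{d-1}(M-e)+g_{d-2}(M/e)=g_{d-1}.$$
Lemma \ref{glue} now yields $\partial_d(g_d)\le g_{d-1}$, a contradiction. This proves \eqref{allfail}. By log-concavity, it follows that $g_{d-1}(M/e)\le0$ for every $e$.

Next we bound the rank. By \eqref{good} and the first assertion of Lemma \ref{entropy}, $\sum_eh_{s-1}(M/e)\ge h_s>0$. So for some $e$ the $h$-vector of $M/e$ ends in degree $s-1$. Being strongly flawless, it has $g_i(M/e)\ge0$ for $2i\le s$. Hence \eqref{allfail} forces $2(d-2)>s$. Together with $d\le s$, this gives
\begin{equation}\label{rank}
r\le2d-4\qquad\text{and}\qquad d\ge5.
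\end{equation}

Define $\Delta$, $\tau$ and $t$ as in Lemma \ref{upper}, and note that $0<\tau,t<1$. Lemma \ref{failure} provides $z\ge2$ such that, with $v=v_z\ge1$,
$$g_d<\tbinom{z+d}d\qquad\text{and}\qquad d\Delta\ge vg_{d-1}.$$
The second inequality says that $t\ge v/(v+d)$. Let $b=B_d(M)/h_d$. By Lemma \ref{entropy}, $b\le d-1$ and
\begin{equation}\label{final}
2^b\le h_d(1-\tau)^d\eu^{-c_d\tau}<\tbinom{z+d}d\,\tau^{-1}(1-\tau)^d\,\eu^{-c_d\tau}.
\end{equation}

In view of \eqref{good}, Lemma \ref{upper} applies with $\psi=d-b$. If $b\le2$, then $\psi\ge r/2$ by \eqref{rank}, and the right side of \eqref{hodge} is unbounded as $m\to\infty$. Hence $b>2$. Take $m=\psi/(b-2)$, so that $1+m=(d-2)/(b-2)$. By \eqref{rank},
$$(1+m)^2\psi-\frac{m^2r}2\ge(1+m)^2\psi-m^2(d-2)=(d-2)m\ge\frac{sm}2.$$
Thus \eqref{hodge} gives $\tau-t\ge m\tau(1-t)/d+mt/2$, or equivalently,
$$\tau\Big(1-\frac md\Big)\ge t\Big(1+\frac m2-\frac{m\tau}d\Big).$$
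The last factor is positive, so we may replace $t$ by $v/(v+d)$. This yields $\tau(v+d-m)\ge v(1+m/2)$. On substituting $m=(d-b)/(b-2)$ we obtain exactly \eqref{mean}. Lemma \ref{numeric} now contradicts \eqref{final}.
\end{proof}

\begin{example}
The uniform matroid of rank $r\ge3$ on $r+c$ elements, where $c\ge2$, has $g_i=\binom{c-2+i}i$ for $0\le i\le s=r-1$. So $g_{i+1}=g_i^{\langle i\rangle}$ for all $1\le i<s$. Thus Theorem \ref{main} is sharp in every degree, and its range can be the whole $h$-vector.
\end{example}

Although the Artinian reductions of the Stanley--Reisner ring of $BC(M)$ may lack $g$-elements, some algebra with the same Hilbert function always has one. This follows from Theorem \ref{main} and the characterization of the Hilbert functions of Lefschetz algebras by Harima, Migliore, Nagel and Watanabe \cite{HMNW}. We include a short version of their construction.

\begin{corollary}\label{cor:slp}
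Let $M$ be a loopless matroid. Over any field there are a standard graded Artinian algebra $A$ with $\dim A_i=h_i(M)$ and a linear form $\ell$ such that $\ell^j\colon A_i\to A_{i+j}$ has maximal rank for all $i,j$. In particular, $\ell$ is a $g$-element.
\end{corollary}

\begin{proof}
By Theorem \ref{main} there is an order ideal $\Gamma$ of monomials with degree sequence $(g_0,\ldots,g_p)$. List $\Gamma$ by increasing degree, and let $\Gamma_i$ consist of its first $h_i$ members. For $i\le p$ these are the members of degree at most $i$, while $\Gamma_i\subseteq\Gamma_{i-1}$ for $i>p$. So, for a new variable $\ell$, the monomials $u\ell^{\,i-\deg u}$ with $u\in\Gamma_i$ form an order ideal. Let $A$ be the monomial algebra with this basis. The rank of $\ell^j\colon A_i\to A_{i+j}$ is $|\Gamma_i\cap\Gamma_{i+j}|=\min\{h_i,h_{i+j}\}$. The last assertion follows from $h_i\le h_{s-i}$ for $i\le s/2$.
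\end{proof}

The $h$-vector of the independence complex of a matroid is the $h$-vector of a broken circuit complex \cite[Theorem 4.2]{Bry77}. The same is true of the $h$-vector of the Orlik--Terao algebra of a complex hyperplane arrangement \cite[Theorem 4]{PS06}. Hence we obtain:

\begin{corollary}\label{cor:in}
The conclusions of Theorem \ref{main} and Corollary \ref{cor:slp} hold for the $h$-vector of the independence complex of any matroid, and for the $h$-vector of the Orlik--Terao algebra of any central complex hyperplane arrangement.
\end{corollary}

\section{Concluding remarks}\label{sec4}

Theorem \ref{main} is not a formal consequence of Theorem \ref{known} and the fact that the $h$-vector is itself an $O$-sequence. For instance, $(1,6,12,23,12,6,1)$ is a log-concave and strongly flawless $O$-sequence. Its $g$-vector is $(1,5,6,11)$, and $11>6^{\langle2\rangle}=10$.

A natural alternative route would have been the strong log-concavity conjecture of Brylawski \cite{Bry82}. As stated in \cite[Section 4]{JKL}, it predicts that the numbers $h_i/\binom{h_1+i-1}i$ form a log-concave sequence. In this form it is false. The parallel connection of a $3$-circuit and a $5$-circuit has $h$-vector $(1,2,2,2,1)$. The normalized sequence is $(1,1,\frac23,\frac12,\frac15)$, and $(\frac23)^2<1\cdot\frac12$.

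Finally, the algebra in Corollary \ref{cor:slp} is built from the numbers $h_i$ alone, and its Lefschetz property depends on both Theorem \ref{known} and Theorem \ref{main}. This leaves the following problem.

\begin{question}
Can one construct, directly from an arbitrary loopless matroid $M$, a standard graded algebra with Hilbert function $(h_0,\ldots,h_s)$ that has a $g$-element?
\end{question}

\end{document}
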